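\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mytheorem}{Theorem}
\newtheorem{mycorollary}[mytheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\sP}{\mathsf P}
\newcommand{\tM}{\widetilde M}
\newcommand{\tA}{\widetilde A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Dirichlet-to-Neumann map in one degree]{The Dirichlet-to-Neumann map for forms of one degree determines a smooth manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sharafutdinov and Shonkwiler proved that their Dirichlet-to-Neumann operator $\Phi$ on $k$-forms determines the $k$th Betti number of a compact Riemannian $n$-manifold with boundary. We show that for $n\ge3$ and $k\le n-2$ it determines the manifold itself, up to isometry if $n\ne2k+2$ and up to conformal equivalence if $n=2k+2$. The same is true of Belishev and Sharafutdinov's operator $\Lambda$, measured on any open piece of the boundary, and for $\Lambda$ the result is sharp. The pair $(\Phi,\Psi)$ in any one degree determines the manifold up to isometry. The metrics are only assumed to be smooth.
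\end{abstract}

\maketitle

\section{Introduction}

We ask how much of a Riemannian manifold $(M,g)$ with boundary is determined by the Dirichlet-to-Neumann map on differential forms of one fixed degree. For functions this is the anisotropic Calder\'on problem. Lassas and Uhlmann solved it for surfaces and for real-analytic manifolds \cite{LU}. A solution for smooth metrics on a given manifold of dimension $n\ge3$ was released by OpenAI in October 2026 \cite{O1}; a formal verification is announced in \cite{CO}. The companion manuscript \cite{O2} treats connection Laplacians of rank two.

On forms there are the operator $\Pi$ of Joshi and Lionheart \cite{JL} and the operator $\Lambda$ of Belishev and Sharafutdinov \cite{BS}. Sharafutdinov and Shonkwiler \cite{SS} split $\Pi$ into two operators $\Phi$ and $\Psi$. Writing a subscript for the restriction to $k$-forms, their first theorem is the formula $\beta_k(M)=\dim\ker\Phi_k$. Part of the cup product was recovered from $\Lambda$ in \cite{Sh}.

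Except in degrees that reduce to the case of functions, the metric has been recovered only under extra hypotheses. Krupchyk, Lassas and Uhlmann recovered real-analytic manifolds from $\Pi_k$ \cite{KLU}. Jin and Wang \cite{JW} recently showed that $\Lambda_k$ determines the boundary jet of a smooth metric, and that it determines the manifold if the metric is real-analytic or has harmonic curvature. We remove these hypotheses. All manifolds below are smooth, compact, connected and oriented, of dimension $n\ge3$, and identifications of boundaries preserve orientation.

\begin{mytheorem}\label{thm:Lambda}
Let the boundaries of $(M_1,g_1)$ and $(M_2,g_2)$ share a nonempty open set $\Gamma$, and let $0\le k\le n-2$. Suppose that $\Lambda^{g_1}\varphi=\Lambda^{g_2}\varphi$ on $\Gamma$ for every $k$-form $\varphi$ with compact support in $\Gamma$. Then there is a diffeomorphism $\kappa:M_2\to M_1$, equal to the identity on $\Gamma$, which is an isometry if $n\ne2k+2$ and is conformal if $n=2k+2$.
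\end{mytheorem}

This is best possible, since $\Lambda_{n-1}=0$ and $\Lambda_k$ is conformally invariant when $n=2k+2$. For the operators of \cite{SS} we obtain the following.

\begin{mytheorem}\label{thm:Phi}
Let $(M_1,g_1)$ and $(M_2,g_2)$ have the same nonempty boundary.
\begin{enumerate}
\item If $\Phi_k^{g_1}=\Phi_k^{g_2}$ for one $k$ with $0\le k\le n-2$, then the conclusion of Theorem~\ref{thm:Lambda} holds with $\Gamma$ the whole boundary.
\item If $(\Phi_k^{g_1},\Psi_k^{g_1})=(\Phi_k^{g_2},\Psi_k^{g_2})$ for one $k$ with $0\le k\le n-1$, then the manifolds are isometric by a map fixing the boundary.
\end{enumerate}
\end{mytheorem}

Since $(\Phi_k,\Psi_k)$ is the first column of $\Pi_k$, part (2) extends the theorem of \cite{KLU}, with data on the whole boundary, to smooth metrics. Part (1) replaces one Betti number by the whole topology. In particular, it settles in each single degree the question about cup products raised in \cite{BS,SS}.

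\begin{mycorollary}
For each $k\le n-2$, either of the operators $\Phi_k$ and $\Lambda_k$ determines the diffeomorphism type of $M$, and so its fundamental group and its absolute and relative cohomology rings.
\end{mycorollary}

The plan of the proof comes from \cite{O1,O2}, and is also used in \cite{CJLT}. One attaches a cap and continues a kernel which solves one equation in each variable. Its flux through shrinking spheres is then estimated by comparing the operators that raise and lower the degree of spherical harmonics, and a continuity argument lets the radii tend to zero. A finite-type system for the first moments of the flux appears in \cite{O2}. The use of a projection kernel for forms, and its loss of rank at the boundary, are due to Jin and Wang \cite{JW}. Identifying points by evaluating solutions follows \cite{LLS}.

The theorems of \cite{O1,O2} do not apply here, because $\Lambda_k$ does not directly supply a Green kernel and the bundles have arbitrary rank. Our main step is Theorem~\ref{thm:local}, a continuation theorem for systems of any rank and for kernels with poles of any order. We prove it in full, and quote no result from \cite{O1,O2}.

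Two questions about $\Phi$ alone remain open. We do not know whether $\Phi_{n-1}$ determines the manifold, or whether $\Phi_k$ determines the conformal factor when $n=2k+2$. In both cases our proof also needs $\Psi_k$.

\section{The operators $\Phi$, $\Psi$ and $\Lambda$}

Let $i:\partial M\to M$ be the inclusion. A \emph{harmonic field} is a closed and co-closed form. The harmonic $p$-fields with $i^*F=0$ make up $\cH_D^p(M)$, and those with $i^*\!\star F=0$ make up $\cH_N^p(M)$. We use the Hodge theory of \cite{Schwarz}. For $\varphi\in\Omega^k(\partial M)$,
\[
\Phi\varphi=i^*\!\star d\omega,\quad \Psi\varphi=i^*\delta\omega,\qquad\text{where}\quad
\Delta\omega=0,\quad i^*\omega=\varphi,\quad i^*\!\star\omega=0.
\]
Also $\Lambda\varphi=i^*\!\star d\omega$, where now $\delta d\omega=0$ and $i^*\omega=\varphi$. These two conditions determine $d\omega$, and the solution used in \cite{BS} satisfies them. By Green's formula the forms $\int\varphi\wedge\Lambda\varphi'$ and $\int\varphi\wedge\Phi\varphi'$ are symmetric, and
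\begin{align*}
\textstyle\int_{\partial M}\varphi\wedge\Lambda\varphi&=\min\{\|d\omega\|^2: i^*\omega=\varphi\},\\
\textstyle\int_{\partial M}\varphi\wedge\Phi\varphi&=\min\{\|d\omega\|^2+\|\delta\omega\|^2: i^*\omega=\varphi,\ i^*\!\star\omega=0\}.
\end{align*}

\begin{lemma}\label{lem:relations}
We have $\Lambda\Phi=\pm d_\partial\Psi$, and
\[
\int_{\partial M}\varphi\wedge\Lambda\varphi=\min_{\chi\in\Omega^{k-1}(\partial M)}\int_{\partial M}(\varphi+d_\partial\chi)\wedge\Phi(\varphi+d_\partial\chi).
\]
\end{lemma}

\begin{proof}
If $\omega$ defines $\Phi\varphi$, then $\star d\omega$ is harmonic and co-closed, with trace $\Phi\varphi$. So $\Lambda\Phi\varphi=\pm i^*\delta d\omega=\mp d_\partial\Psi\varphi$.

The left side of the second formula is unchanged by adding an exact form to $\varphi$, so it is at most the right side. Conversely, write a minimizer for $\Lambda$ as $\omega=d\eta+\omega'$ with $\delta\omega'=0$ and $i^*\!\star\omega'=0$ \cite[Section~2.4]{Schwarz}. Then $\omega'$ has trace $\varphi-d_\partial i^*\eta$ and energy $\|d\omega\|^2$.
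\end{proof}

We will prove Theorem~\ref{thm:Lambda} in a slightly stronger form.

\begin{proposition}\label{prop:main}
The conclusion of Theorem~\ref{thm:Lambda} holds if, for every $k$-form $\varphi$ with compact support in $\Gamma$, the form $\Lambda^{g_1}\varphi-\Lambda^{g_2}\varphi$ agrees on $\Gamma$ with an element of $i^*\!\star\cH_D^{k+1}(M_2)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:Phi}]
By Lemma~\ref{lem:relations}, $\Phi_k$ determines $\Lambda_k$. This gives (1), and it gives (2) when $k=0$ or $n=2k$.

In the other cases put $l=n-k-1$, so that $0\le l\le n-2$ and $n\ne2l+2$. By the lemma, $\Lambda_l^{g_1}-\Lambda_l^{g_2}$ vanishes on the image of $\Phi_k$. That image is the annihilator of $i^*\cH_N^k(M_2)$ \cite[Lemma~3.1]{SS}. By symmetry the difference takes values in $i^*\cH_N^k(M_2)=i^*\!\star\cH_D^{l+1}(M_2)$, and Proposition~\ref{prop:main} applies in degree $l$.
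\end{proof}

\section{Mixed solutions and the local theorem}

An operator of \emph{Laplace type} has the form $L=-g^{ij}\partial_i\partial_j+B^i\partial_i+C$, with smooth real matrices $B^i$, $C$ and a metric $g$. Its solutions have the unique continuation property \cite{Aron}. Fix two such operators $L_1,L_2$ of the same rank, with metrics $g_1,g_2$. The word \emph{solution}, unqualified, refers to $L_1$.

A \emph{mixed solution} is a matrix function $K(x,y)$ whose rows are annihilated by the transpose $L_1^t$ in $x$ and whose columns are annihilated by $L_2$ in $y$. Since $L_1^t+L_2$ is of Laplace type, mixed solutions are smooth and have unique continuation. If $\chi$ is a cutoff and $u$ is a solution near $\supp\chi$, the \emph{flux} is
\[
K[u](y)=\int K(x,y)\,[L_1,\chi]u(x)\,dx .
\]
It involves $K$ only for $x\in\supp d\chi$, and it solves $L_2$. It is unchanged if $\chi$ is altered within the region where $K(\cdot,y)$ and $u$ are defined.

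\begin{theorem}\label{thm:local}
Let $L_1,L_2$ be of Laplace type near $0\in\R^n$, $n\ge3$, with $g_1(0)$ Euclidean. Let $W$ be an open ball with $0\in\partial W$. Suppose that, near $0$:
\begin{enumerate}
\item $g_1=g_2$ on $W$;
\item $K$ is a mixed solution on $\{x\ne y:\ x\in W\text{ or }y\in W\}$;
\item $K[u](y)=Au(y)$ whenever $y\in W$ and $\chi=1$ near $y$. Here $A$ is a differential operator of order $m$ near $0$, whose principal symbol at $0$ is a nonzero matrix at every nonzero complex null covector.
\end{enumerate}
Then, after a change of the $y$-coordinates which is the identity on $W$, the metrics $g_1$ and $g_2$ are conformal near $0$. Moreover there is a differential operator $\tA$ of order $m$ near $0$ which takes solutions of $L_1$ to solutions of $L_2$, and which agrees with $A$ on solutions in $W$.
\end{theorem}

The proof occupies Sections~\ref{sec:extend}--\ref{sec:spheres}. We record here some algebra that is needed both there and in the application.

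Let $\cS^j$ be the bundle of matrix-valued, $g_1$-trace-free symmetric $j$-tensors. We identify these with homogeneous polynomials on the complex null cone $\{g_1^{il}\zeta_i\zeta_l=0\}$. The \emph{reduced jet} of a solution consists of the trace-free symmetric parts of its covariant derivatives, and it determines the full jet of the same order. Any finite reduced jet is attained by a solution on a small ball. To see this, rescale the ball and use harmonic polynomials as Dirichlet data. Hence every differential operator agrees on solutions with a unique \emph{normal form} $\sum_j a_j\nabla^j$, where $a_j$ is a section of $\cS^j$.

\begin{lemma}\label{lem:finite}
Let $\mathcal F$ be one of the following, where $B$ has order zero.
\begin{enumerate}
\item The operator $\zeta\cdot\nabla+B:\cS^j\to\cS^{j+1}$.
\item The operator $\pi(\zeta\cdot\nabla+B)$ on the subbundle of $\cS^{m+1}$ orthogonal to all $(X\cdot\zeta)a$. Here $a$ is a section of $\cS^m$ with no zeros on the punctured cone, $X$ ranges over vectors, and $\pi$ is the orthogonal projection whose kernel consists of the products $h(\zeta,\zeta)a$ with $h$ a scalar quadratic form.
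\end{enumerate}
Then along any path a finite jet of $v$ satisfies a linear ordinary differential equation whose source is linear in a finite jet of $\mathcal Fv$.
\end{lemma}

\begin{proof}
We claim that the symbol is injective at every complex $\xi\ne0$. In case (1) this holds because, for $n\ge3$, the cone is irreducible and lies in no hyperplane. In case (2), suppose $(\xi\cdot\zeta)v=h(\zeta,\zeta)a$ on the cone. Then $h(\zeta,\zeta)/(\xi\cdot\zeta)$ is regular on the punctured cone and homogeneous of degree one. A smooth quadric is projectively normal, so this function is a linear form $X\cdot\zeta$. Thus $v=(X\cdot\zeta)a$, and so $v=0$.

By the Nullstellensatz some prolongation of the symbol is injective, that is, $\mathcal F$ is of finite type \cite{Spencer}. Hence all derivatives of $v$ of some order are linear combinations, with smooth coefficients, of lower derivatives of $v$ and derivatives of $\mathcal Fv$.
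\end{proof}

\section{Recovering $M$ from $\Lambda$}

In this section we deduce Proposition~\ref{prop:main} from Theorem~\ref{thm:local}. Put $p=k+1$, so that $0<p<n$. We call the case $n=2p$ \emph{critical}. In that case the star on $p$-forms depends only on the conformal class, and hence so do $\Lambda_k$ and the harmonic $p$-fields.

\subsection{A common cap}
On $\Gamma$ the operator $\Lambda^{g_1}-\Lambda^{g_2}$ is symmetric and of finite rank, so it is smoothing. If $\gamma$ is the induced metric, the quadratic form of $\Lambda$ has principal symbol $\sqrt{\det\gamma}\,|\xi|^{-1}|\xi\wedge a|^2$ (see \cite[Section~1]{JW}). Therefore $|\xi|_{\gamma_1}/|\xi|_{\gamma_2}$ is rational in $\xi$. Positive quadratic forms in $n-1\ge2$ variables are irreducible over $\R$, so $\gamma_2=c\gamma_1$, and then $c^{n/2-p}=1$. After a conformal change of $g_2$ in the critical case, we have $\gamma_1=\gamma_2$ near any given compact subset of $\Gamma$.

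We now quote \cite[Theorem~1.1]{JW}: if the operators $\star_\partial\Lambda_k^{g_j}$ differ by a smoothing operator on a boundary domain, then in suitable collars $g_1$ and $g_2$ have the same Taylor series along it, up to a conformal factor in the critical case. We absorb that factor into $g_2$.

Choose a small function $b\ge0$ in $C_c^\infty(\Gamma)$, not identically zero. Push both boundaries outward to the graph of $b$, and extend the two metrics in the same way. This gives smooth manifolds $\tM_j\supset M_j$ with a common open cap $V=\tM_j^\circ\setminus M_j$.

\begin{lemma}\label{lem:P}
There are bounded self-adjoint operators $\sP_j$ on the $L^2$ $p$-forms of $\tM_j$ such that, for smooth $f$ with compact support in the interior, $\sP_jf$ is smooth and
\begin{equation}\label{eq:P}
d\sP_jf=0,\qquad \delta\sP_jf=\delta f,\qquad i^*\sP_jf=0.
\end{equation}
If $\supp f\subset V$, then $\sP_1f=\sP_2f$ on $V$.
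\end{lemma}

\begin{proof}
Start with the orthogonal projections onto the closure of $\{d\alpha:i^*\alpha=0\}$, which satisfy \eqref{eq:P}. Let $\supp f\subset V$ and write $\sP_1f=d\alpha$ with $i^*\alpha=0$. The trace $\varphi$ of $\alpha$ on $\partial M_1$ is supported in $\supp b$, and $\delta d\alpha=0$ in $M_1$. By hypothesis there is a harmonic field on $M_2$ whose tangential trace is $d_\partial\varphi$ and whose star has trace $\Lambda^{g_1}\varphi$ on $\Gamma$. This field has the same full boundary value on $\Gamma$ as $\sP_1f$.

Glue it to $\sP_1f|_V$. The result is a Lipschitz form $F$ on $\tM_2$ with $dF=0$, $\delta F=\delta f$ and $i^*F=0$. So $F-\sP_2f\in\cH_D^p(\tM_2)$.

Thus on $V$ the symmetric operator $\sP_1-\sP_2$ has its range in $\cH_D^p(\tM_2)|_V$. It therefore equals $\sum c_{il}\lambda_i\langle\lambda_l,\cdot\rangle$, with $\lambda_i\in\cH_D^p(\tM_2)$ and $(c_{il})$ symmetric. Adding this operator to $\sP_2$ preserves \eqref{eq:P}.
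\end{proof}

By symmetry, $\sP_j\delta=0$, $\sP_jd=d$ and $\sP_j\Delta=d\delta$ on compactly supported forms. Off the diagonal, the kernel of $\sP_j$ is a harmonic field in each variable. Fix a ball $V_0\Subset V$, and call the smooth $p$-forms with compact support in $V_0$ \emph{sources}.

\begin{lemma}\label{lem:separate}
For distinct interior points $x,x'$, the map $f\mapsto(\sP_jf(x),\sP_jf(x'))$ on sources is onto. At each boundary point $x$, some source has $\sP_jf(x)\ne0$.
\end{lemma}

\begin{proof}
Let $a$ be a sum of point masses at $x$ and $x'$ which annihilates the image. Then $v=\sP_ja$ vanishes on $V_0$ and is a harmonic field off $\{x,x'\}$, so it is supported at these points. Since $\Delta v=d\delta a$, the distribution $v$ has order zero. Now $dv=0$ and $p<n$ force $v=0$. Then $\delta a=\delta v=0$ and $p>0$ force $a=0$.

Let $x$ be a boundary point. The functional $f\mapsto\sP_jf(x)$ is represented in the interior by harmonic fields. If it vanishes on sources, it therefore vanishes on all compactly supported $f$. Take half-space coordinates at $x$, orthonormal there, and put $f=\chi\,dz^I$, where $|I|=p$, $n\in I$, and $\chi\geq0$ is a small nonzero radial bump centered at $e_n$. Apply $\sP_j$ to $f(\cdot/\epsilon)$ and undo the scaling.

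The resulting forms are bounded in $L^2$. By elliptic estimates a subsequence converges smoothly, up to the boundary, to an $L^2$ solution of \eqref{eq:P} in the Euclidean half-space. By reflection, the $dz^I$ component of this solution at $0$ is a nonzero multiple of
\[
\sum_{l\in I}\partial_l^2|z-e_n|^{2-n}\Big|_{z=0}=(n-2)(n-p).
\]
This is not zero.
\end{proof}

In the critical case we make one more conformal change. By the lemma and compactness, there are finitely many sources with $\sum_l|\sP_jf_l|^2>0$ on $\tM_j$ for $j=1,2$. Rescale $g_j$ so that this sum is $1$. The metrics still agree on $V$, and Lemma~\ref{lem:P} still holds. Now any conformal map satisfying \eqref{eq:match} below is an isometry.

\subsection{Continuing the isometry}
A \emph{match} is a local isometry $\kappa:\mathcal U\to\tM_1^\circ$, defined on a connected open set $\mathcal U\subset\tM_2^\circ$, which is the identity on the component of $V$ containing $V_0$ and satisfies
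\begin{equation}\label{eq:match}
\kappa^*\sP_1f=\sP_2f\quad\text{for all sources }f.
\end{equation}
By Lemma~\ref{lem:separate}, matches are injective and agree on overlaps, so there is a maximal one. By unique continuation from $V_0$, it identifies the kernels of $\sP_1$ and $\sP_2$ on $\mathcal U\times\mathcal U$ off the diagonal.

\begin{lemma}\label{lem:all}
The maximal match is defined on all of $\tM_2^\circ$.
\end{lemma}

\begin{proof}
Otherwise some small geodesic ball in $\mathcal U$ has an interior point $y_*\notin\mathcal U$ on its boundary. As $y\to y_*$ in this ball, $\kappa(y)$ tends to a point $x_*$, and $\sP_2f(y_*)$ is the pullback of $\sP_1f(x_*)$ by a fixed linear isometry. The values $\sP_2f(y_*)$ are arbitrary, while $i^*\sP_1f=0$. So $x_*$ is an interior point. By Lemma~\ref{lem:separate} it is not in $\overline V_0$.

Using exponential maps at a nearby point of the ball, extend $\kappa$ from the ball to a diffeomorphism near $y_*$. This gives common coordinates centered at $y_*$, and a coordinate ball $W$ touching $y_*$ on which $\kappa$ is the identity.

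Let $L_j$ be the Hodge Laplacian of $g_j$ on $p$-forms. Let $K(x,y)$ be the kernel of $\sP_1$ if $y\in W$ and the kernel of $\sP_2$ if $x\in W$, with $x$ the variable of integration. Since $\sP_1\Delta=d\delta$, its flux is $A=d\delta$. The symbol $-\zeta\wedge\iota_\zeta$ does not vanish for null $\zeta\neq0$, because $0<p<n$. So Theorem~\ref{thm:local} applies. After changing coordinates we have $g_2=e^{2\sigma}g_1$ near $y_*$, and we have the operator $\tA$.

Suppose that $n\ne2p$. We show that $\sigma=0$. Let $u$ be a $g_1$-harmonic form on a ball about $y_*$, and put $F=\tA u$. The forms $dF$ and $\delta_2F$ are $g_2$-harmonic and vanish on $W$, so they vanish. The equation $\delta_2F=0$ means $\delta_1F=(n-2p)\iota_{\nabla\sigma}F$. Hence
\[
\Delta_1F=(n-2p)\,d\iota_{\nabla\sigma}F .
\]
Let $a_2$ be the principal symbol of $\tA$, and compare terms of order three in $u$. On the null cone, $dF=0$ gives $\zeta\wedge a_2=0$. The displayed equation then gives
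\[
-2\,\zeta\cdot\nabla a_2=(n-2p)(\zeta\cdot\nabla\sigma)\,a_2,
\]
where $\nabla$ is the Levi-Civita connection of $g_1$. Put $c=e^{(2p-n)\sigma/2}$. Then $\zeta\cdot\nabla$ annihilates both $a_2/c$ and the symbol of $d\delta$, and these agree on $W$. By Lemma~\ref{lem:finite}(1) they agree near $y_*$. So $\tA-c\,d\delta$ has order at most one on solutions.

Solutions with $d\delta u=0$ have arbitrary $1$-jets near $y_*$. Indeed, rescale a small ball about $y_*$ to unit size, and let $u_0$ be the harmonic form with the boundary values of a given affine form. Let $G_a$ and $G_r$ be the absolute and relative Green operators of the ball, and put
\[
u=u_0-(G_a-G_r)\,d\delta u_0 .
\]
As $d\delta u_0$ is a harmonic field, its image under $G_a$ is closed and its image under $G_r$ is co-closed. Hence $\Delta u=0$ and $d\delta u=0$. As the ball shrinks, $u$ tends to the affine form.

For such $u$ we have $\tA u=0$ by unique continuation from $W$. It follows that $\tA=c\,d\delta$ on solutions, and so $dc\wedge d\delta u=0$ for every solution $u$. The value of $d\delta u$ at a point is arbitrary: prescribe $2$-jets such as $(x_1^2-x_n^2)\,dx^1\wedge\dots\wedge dx^p$. Since $p<n$, we get $dc=0$ and hence $\sigma=0$.

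In either case the two metrics have the same harmonic $p$-fields near $y_*$. So \eqref{eq:match} extends from $W$ by unique continuation, and the match extends across $y_*$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Exchanging the manifolds in Lemma~\ref{lem:all} gives a map in the opposite direction, which is the inverse of $\kappa$ by Lemma~\ref{lem:separate}. An isometry of the interiors extends to the completions, and the extension is smooth in boundary normal coordinates. By Lemmas~\ref{lem:P} and~\ref{lem:separate}, $\kappa$ is the identity on all of $V$. So it maps $M_2$ onto $M_1$ and fixes $\{b>0\}$. For the original metrics it is an isometry, or conformal in the critical case.

It remains to see that $\kappa|_{M_2}$ does not change when $\{b>0\}$ is enlarged. Two such maps differ by a self-map of $M_2$ which preserves harmonic $p$-fields and fixes an open part of the boundary. Its differential there is the identity, so it fixes every harmonic $p$-field by uniqueness for the Cauchy problem. By Lemma~\ref{lem:separate} it is the identity. Hence $\kappa$ fixes all of $\Gamma$.
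\end{proof}

\section{Extending mixed solutions}\label{sec:extend}

Call $\phi$ a \emph{weight} for $g$ at a point if $d\phi\ne0$ there and
\[
\nabla^2\phi(e,e)+\nabla^2\phi(v,v)>0\quad\text{for $e=\nabla\phi/|\nabla\phi|$ and all unit $v\perp e$.}
\]
The condition is open and conformally invariant. If $d\phi\ne0$ on a compact set, then $e^{C\phi}$ is a weight there for large $C$. If $\phi$ is a weight on the closure of a bounded open set $X$, then H\"ormander's Carleman estimate \cite[Theorem~28.2.3]{Hor} gives
\begin{equation}\label{eq:carleman}
\|e^{\lambda\phi}v\|\le C\|e^{\lambda\phi}Lv\|,\qquad v\in C_c^\infty(X),\quad \lambda\ge\lambda_0 .
\end{equation}
This holds for any $L$ of Laplace type with metric $g$, and for $v$ with values in a Hilbert space, since the full estimate absorbs lower-order terms.

The next lemma is a Hartogs theorem. Its proof uses the classical device of a Carleman function; compare \cite{Tark}, and the product continuation in \cite{O1}.

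\begin{lemma}\label{lem:hartogs}
Let $X,Y$ be bounded open sets, $\phi$ a weight for $g_1$ on $\overline X$, and $\psi\le b$ a weight for $g_2$ on $\overline Y$, where $b$ is a constant. Let $K$ be a mixed solution outside a closed subset $Z$ of $X\times Y$. Suppose there are compact sets $X_0\subset X$ and $Y_0\subset Y$ such that, for $(x,y)\in Z$,
\[
\phi(x)\ge-b\ \Rightarrow\ x\in X_0,\qquad \phi(x)+\psi(y)\ge0\ \Rightarrow\ y\in Y_0 .
\]
Then there is a mixed solution on $\{\phi(x)+\psi(y)>0\}$ which equals $K$ at $(x,y)$ whenever $Z$ misses $\{\phi\ge-\psi(y)\}\times\{y\}$ or misses $\{x\}\times\{\psi\ge\psi(y)\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:carleman}, $L_1^t$ on $C_c^\infty(X)$ has left inverses $G_\lambda$ which are uniformly bounded in the norms $\|e^{\lambda\phi}\cdot\|$. Fix $\chi\in C_c^\infty(X)$ equal to $1$ near $X_0$. Fix $\epsilon>0$ and a smooth function $\beta$ which is $0$ on $(-\infty,\epsilon/2]$ and $1$ on $[\epsilon,\infty)$. Then
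\[
f_y=\beta(\phi+b)\,[L_1^t,\chi]K(\cdot,y)
\]
is defined for all $y\in Y$ and solves $L_2$ in $y$.

Call $y$ \emph{good} if $Z$ misses $\{\phi\ge-\psi(y)\}\times\{y\}$. All $y\notin Y_0$ are good. For good $y$, the function $v_y=\beta(\phi+\psi(y))\chi K(\cdot,y)$ is in $C_c^\infty(X)$, and $L_1^tv_y-f_y$ is supported in $\{\phi+\psi(y)\le\epsilon\}$. Hence
\[
\|e^{\lambda(\phi+\psi(y))}(G_\lambda f_y-v_y)\|\le Ce^{\epsilon\lambda}.
\]
So the $L^2(X)$-valued function $D_\lambda(y)=e^{\lambda\phi}(G_{\lambda+1}-G_\lambda)f_y$, which solves $L_2$, satisfies $e^{\lambda\psi}\|D_\lambda\|\le Ce^{\epsilon\lambda}$ locally uniformly off $Y_0$. Apply \eqref{eq:carleman} in $y$ with a cutoff equal to $1$ near $Y_0$, and use interior estimates. This gives $e^{\lambda\psi}\|D_\lambda\|\le Ce^{2\epsilon\lambda}$ locally uniformly in all of $Y$.

Therefore, as $\lambda\to\infty$ through the integers, $G_\lambda f_y$ converges on $\{\phi+\psi>2\epsilon\}$. The limit $\widetilde K$ solves $L_2$ and equals $\chi K$ for good $y$.

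Since $\psi$ has no local maximum, every component of a superlevel set of $\psi$ leaves $Y_0$. Test $L_1^t\widetilde K$ against a function of $x$ supported where $\chi=1$. The result solves $L_2$ on such a superlevel set and vanishes off $Y_0$, so it vanishes. The same unique continuation shows that $\widetilde K$ is independent of $\epsilon$ and $\chi$, and gives the last assertion.
\end{proof}

We now use this lemma to shrink tubes about the diagonal. Let $\hat g$ be a metric on a ball $X$, with distance $\hat d$, let $\Omega\subset X$ be open, and let $0<c_0<c_1$. Assume that the closed $\hat g$-balls of radius $c_1$ about points of $\Omega$ are compact, lie within the injectivity radius, and have negative curvature.

For a geodesic segment from $y$ to $x$, consider the hypersurface formed by the geodesics normal to it at its midpoint. Let $b$ be the signed distance from this hypersurface, increasing toward $x$. Call the segment \emph{admissible} if $b$ is a weight for $g_1$ at $x$ and $-b$ is a weight for $g_2$ at $y$. Suppose the segment has length $c$ and the curvature along it is at most $-\gamma^2$. Then $\hat\nabla^2b$ annihilates the tangent, and on the normal space the Riccati equation gives
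\begin{equation}\label{eq:riccati}
\hat\nabla^2b(x)\ge\gamma\tanh(\gamma c/2),\qquad -\hat\nabla^2b(y)\ge\gamma\tanh(\gamma c/2).
\end{equation}

\begin{lemma}\label{lem:sweep}
Let $Y\subset\Omega$ be compact, and suppose that all segments starting in $Y$ with length in $[c_0,c_1]$ are admissible. Then a mixed solution on the subset $\{\hat d>c_1\}\cup\{\hat d>c_0,\ y\notin Y\}$ of $X\times\Omega$ extends to $\{\hat d>c_0\}$.
\end{lemma}

\begin{proof}
Extensions to $\{\hat d>c\}$ are unique, because the fibers over each $y$ are connected. Let $c$ be the least level reached, and suppose $c>c_0$. Take $(x_0,y_0)$ with $\hat d=c$ and $y_0\in Y$, and put
\begin{align*}
\phi(x)&=b(x)-b(x_0)-\epsilon|x-x_0|^2+\epsilon',\\
\psi(y)&=b(y_0)-b(y)-\epsilon|y-y_0|^2 .
\end{align*}
These are weights for small $\epsilon$. Since $b(x)-b(y)\le\hat d(x,y)$ near $(x_0,y_0)$, on $Z=\{\hat d\le c\}$ we have
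\[
\phi+\psi\le\epsilon'-\epsilon|x-x_0|^2-\epsilon|y-y_0|^2 .
\]
So Lemma~\ref{lem:hartogs} applies on balls of radii $l$ and $l'$ about $x_0$ and $y_0$, provided $l'\ll\epsilon l^2$ and $0<\epsilon'\ll\epsilon l'^2$. It gives a mixed solution near $(x_0,y_0)$. This agrees with the given one on $\{\phi+\psi>\epsilon'\}$, and hence on the side $\hat d>c$ near that point.

The local extensions glue in a collar of $\{\hat d=c\}$ by unique continuation. As $Y$ is compact, we reach a lower level, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:cone}
Under the hypotheses of Theorem~\ref{thm:local} there is $\theta>0$ such that, near $(0,0)$, there are mixed solutions on $\{|y|<\theta|x|\}$ and on $\{|x|<\theta|y|\}$ which agree with $K$ when $x\in W$ or $y\in W$.
\end{lemma}

\begin{proof}
Rotate so that $e_n$ is the outward normal of $W$ at $0$. After a sufficiently strong dilation, the metrics are nearly Euclidean on $\{|x|\le3\}$, and the complement of $W$ lies in $\{x_n\ge-|x|^2/12\}$.

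Let $X=\{1<|x|<3,\ x_n>-|x|/2\}$. The function
\[
-(|x|-2)^2+\frac{x_1}{10(|x|+x_n)}
\]
has no critical point on $\overline X$, since the second term is a multiple of a stereographic coordinate. It is at most $-0.8$ where $|x|=1$ or $3$, and at least $-0.2$ where $|x|=2$. Exponentiate it and apply an increasing affine map. We get a weight $\phi$ which is at most $-2$ on the first two spheres and at least $1$ on the third.

In the same way, $-y_n-|y|^2$ gives a weight $\psi$ on $\{|y|\le1/4\}$ with the following properties: $\psi(0)=0$; $\psi\le0$ off $W$; and $\psi<-\max\phi$ off $W$ where $|y|\ge1/8$.

Apply Lemma~\ref{lem:hartogs} with $Y=\{|y|<1/4,\ \psi<1\}$, $b=1$ and $Z=(X\setminus W)\times(Y\setminus W)$. The part of the sphere $|x|=2$ outside $X$ lies in $W$. So $K$ extends to all $x$ near that sphere and all $y$ in a ball about $0$, whose radius does not depend on the dilation. The extensions at different scales agree by unique continuation in $y$ from $W$. This gives the first solution, and the second is symmetric.
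\end{proof}

\section{Proof of the local theorem}\label{sec:local}

We first reduce Theorem~\ref{thm:local} to the vanishing of a fixed smooth function $w$. We then show that if $w$ is bounded by a power of the radius of a tube, it is bounded by a higher power.

\subsection{The choice of coordinates}
Put $N=m+n+1$ and $J=N+3$. Choose solutions $u^\alpha$ whose reduced $J$-jets form a basis at every point near $0$. By Lemma~\ref{lem:cone} the fluxes $Tu^\alpha=K[u^\alpha]$ are defined near $0$. They solve $L_2$ and equal $Au^\alpha$ on $W$. Define $a_j(x,y)\in\cS^j_x$ by
\begin{equation}\label{eq:aj}
Tu^\alpha(y)=\sum_{j\le J}a_j(x,y)\nabla^ju^\alpha(x)\qquad\text{for all }\alpha .
\end{equation}
For $x=y\in\overline W$ this is the normal form of $A$, so there $a_j=0$ for $j>m$. Differentiating \eqref{eq:aj} in $x^l$ gives $\partial_{x^l}a_{m+1}=-\zeta_la_m$ at $(0,0)$. Hence the $n$ equations
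\begin{equation}\label{eq:gauge}
\langle a_{m+1},\zeta_la_m\rangle=0,\qquad l=1,\dots,n,
\end{equation}
have an invertible $x$-Jacobian there. They define a smooth map $y\mapsto x$ which is the identity on $W$, and so is a local diffeomorphism. We use it as the new $y$-coordinate. Lemma~\ref{lem:cone} remains true with a smaller $\theta$.

Write $a_j(y)=a_j(y,y)$ and $\tA=\sum_{j\le m}a_j\nabla^j$. Multiply $L_2$ by a positive function so that $h=g_2^{-1}-g_1^{-1}$ is $g_1$-trace-free. The smooth function
\[
w=(h,a_{m+1},\dots,a_J)
\]
vanishes on $W$, and \emph{it suffices to show that $w=0$ near $0$}. For then the metrics are conformal, and $L_2\tA$ annihilates the $u^\alpha$. As this operator has order at most $m+2\le J$, it annihilates all solutions.

\subsection{Inversion}
Dilate a ball of small radius $\ell$ about $0$ to unit size. Then $W$ contains a unit ball with $0$ on its boundary. Invert in that ball, move its center to the origin, and conjugate the operators by the Kelvin transform. From now on we use these coordinates. The set $W$ contains the part of our domain with $|y|>1$, and the original point $0$ lies on the unit sphere. As $\ell\to0$, on compact subsets of $\R^n\setminus\{0\}$, both operators converge smoothly to the Euclidean Laplacian, and the components of $w$ converge smoothly to $0$.

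\begin{lemma}\label{lem:start}
Let $c>0$. For small $\ell$, after modifying $L_1$ near the origin, there is a mixed solution $U$ on
\[
\{|x|<5,\quad 1/4<|y|<3,\quad |x-y|>c\}
\]
which, for $y\in W$, extends to all $x\ne y$ and has flux $A$.
\end{lemma}

\begin{proof}
Take $0<\eta'\ll\eta\ll c$, and then $\ell$ small. By Lemma~\ref{lem:cone}, $K$ extends to $\{\eta'\le|x|\le2\eta',\ \eta<|y|<3\}$ and to $\{C\eta\le|x|\le4,\ \eta<|y|<2\eta\}$, where $C$ depends only on $\theta$.

Interpolate $L_1$ with the Euclidean Laplacian inside $\{|x|<\eta'\}$. Let $G$ be the Dirichlet Green matrix of the result on the ball $X=\{|x|<5\}$. Let $\chi$ be supported in $\{\eta'<|x|<4\}$ and equal to $1$ on $\{2\eta'\le|x|\le7/2\}$. With this cutoff put
\[
U(x,y)=K[G(\cdot,x)](y),\qquad 4<|x|<5,\quad \eta<|y|<3 .
\]
For $y\in W$ this is $A_yG(y,x)$, which extends to $x\ne y$ and has flux $A$. For $|y|<2\eta$ we may replace $\chi$ by a cutoff supported in $\{|x|<2C\eta\}$, so $U$ extends to $|x|>2C\eta$.

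Apply Lemma~\ref{lem:sweep} with $\hat g$ the hyperbolic metric of $X$, $Y=\{2\eta\le|y|\le1\}$, $c_1$ large, and $\eta\ll c_0\ll c$. The segments in question form a compact family. By \eqref{eq:riccati} they are admissible when $\ell$ is small.
\end{proof}

From now on $T$ denotes the flux of $U$, with a cutoff supported near $y$. On the $u^\alpha$ it agrees with the earlier $T$, by unique continuation from $W$.

\subsection{Shrinking tubes}
Put $t=1-|y|^2$, $\Omega=\{-2<t<3/4\}$ and $\Omega_\tau=\{-1\le t\le\tau\}$. For parameters $0<s\le e^{-2}$ and $0<\eps\le1$, define $\rho\in(0,1]$, $r$, $q$ and $\hat g$ by
\[
\rho+\eps\log\rho=t-s,\qquad r=r_0\rho^3,\qquad q=r/\rho,\qquad \hat g=r^{-2}g_1 .
\]
Here $r_0$ is a small constant, depending only on $n$ and the rank. We take $c=r_0/1000$ in Lemma~\ref{lem:start}. We take $\ell$ so small that on $\{1/4\le|y|\le3\}$ the coefficients of $L_1$ and $L_2$ are within $r_0$ of the Euclidean ones in a high $C^l$ norm. Since $w=0$ for $t\le0$, we may also require
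\begin{equation}\label{eq:flat}
\|w\|_{C^3(\Omega_\tau)}\le\tfrac12\bigl(r_0(\tau/2)^3\bigr)^N,\qquad 0\le\tau\le3/4 .
\end{equation}
Now $r_0$ and $\ell$ are fixed. \emph{No constant below depends on $s$, $\eps$ or $\tau$.}

The function $\rho$ increases with $t$ and with $\eps$, and $\rho\ge t-s$. Put $\sigma=-\log r$. As a function of $t$ it satisfies $\sigma'=-3/(\rho+\eps)\le-3/2$ and $\sigma''\ge0$. So, with respect to $g_1$,
\begin{equation}\label{eq:sigma}
\nabla^2\sigma\ge2g_1,\qquad |\partial^\alpha\sigma|\le C_\alpha\rho^{-|\alpha|}\quad(\alpha\ne0).
\end{equation}
On a plane $\varpi$, the metric $\hat g$ has curvature
\begin{equation}\label{eq:curv}
r^2\bigl(\sec_{g_1}(\varpi)-\operatorname{tr}_\varpi\nabla^2\sigma-|d\sigma|^2_{\varpi^\perp}\bigr)\le-r^2 .
\end{equation}
Also, by \eqref{eq:sigma}, in the coordinates $(x-y)/\rho(y)$ the metric $q(y)^2\hat g$ has uniformly bounded geometry on a ball of fixed radius. In particular $\hat g$-balls of radius $2$ are nearly Euclidean, and $r$ is nearly constant on them. Note that
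\begin{equation}\label{eq:q}
r\le q\le r_0,\qquad q^2\le r_0r,\qquad q^3=r_0r^2 .
\end{equation}

Write $r(\tau)$ for the value of $r$ at $t=\tau$, and consider the inequality
\begin{equation}\label{eq:boot}
\|w\|_{C^3(\Omega_\tau)}\le r(\tau)^N\quad\text{for all }0\le\tau\le3/4 .
\end{equation}
In the next three lemmas we assume \eqref{eq:boot} for all parameters in $[\eps,1]$.

\begin{lemma}\label{lem:exist}
The kernel $U$ extends to $\{\hat d(x,y)>1/2,\ y\in\Omega\}$.
\end{lemma}

\begin{proof}
The extension is already known when $t<0$. It is also known where $\rho\ge1/4$, which includes $t\ge1/2$, and all $t\ge0$ when the parameter is $1$. Pass from $1$ to $\eps$ in finitely many steps, each changing $r$ by a factor of at most $2$. At each step it suffices to apply Lemma~\ref{lem:sweep} with $c_1=1$, $c_0=1/2$ and $Y=\{0\le t\le1/2\}$.

By \eqref{eq:riccati} and \eqref{eq:curv}, $b$ and $-b$ are weights for $\hat g$ at the two ends, with a margin of at least a constant times $r^2$. Replacing $\hat g$ by $r^{-2}g_2$ changes the defining expression by $O(|h|+|\hat\nabla h|)=O(r^N)$. So the segments are admissible when $r_0$ is small.
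\end{proof}

\begin{lemma}\label{lem:bound}
There is a function $\beta$ with $\|\beta\|_{L^2(\Omega_{1/2})}\le C$ such that, for $y\in\Omega_{1/2}$ and every solution $u$ near the closed unit $\hat g$-ball $\hat B_y$ about $y$,
\[
|(T-\tA)u(y)|\le\beta(y)\sup_{\hat B_y}|u| .
\]
\end{lemma}

We prove this in Section~\ref{sec:spheres}.

\begin{lemma}\label{lem:improve}
We have $\|w\|_{C^3(\Omega_\tau)}\le Cr(\tau)^{N+1}$ for $0\le\tau\le1/2$.
\end{lemma}

\begin{proof}
Write $F\prec r^\gamma$ if $\|F\|_{C^l(\Omega_\tau)}\le C_{l,\epsilon}\,r(\tau)^{\gamma-\epsilon}$ for all $l$ and all $\epsilon>0$. For a fixed smooth $F$, this follows by interpolation from $\|F\|_{L^2(\Omega_\tau)}\le Cr(\tau)^\gamma$. In particular $w\prec r^N$.

Let $m<j\le J$. Apply Lemma~\ref{lem:bound} to the combinations of the $u^\alpha$ whose reduced $J$-jet at $y$ is concentrated in degree $j$. These vanish to order $j$ at $y$, so $|a_j|\le C\beta r^j$. Hence $a_{J-1},a_J\prec r^{N+2}$.

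Let $\sum_{j\le J+2}b_j\nabla^j$ be the normal form of $L_2\circ\sum_{j\le J}a_j\nabla^j$. It annihilates the $u^\alpha$, so every $b_j$ is a linear combination of $b_{J+1}$ and $b_{J+2}$, with fixed smooth coefficients. These two depend linearly on $a_{J-1}$, $a_J$ and their derivatives. So $b_j\prec r^{N+2}$ for all $j$. On the null cone the Leibniz rule gives
\[
-b_{j+1}=2\,\zeta\cdot\nabla a_j+B_ja_j+h(\zeta,\zeta)a_{j-1}+2h(\zeta,\nabla a_j)+R_j .
\]
Here $B_j$ is a fixed operator of order zero, and $R_j$ is a linear differential expression in the $a_l$ with $l>j$.

Now descend from $j=J-2$, assuming that $a_l\prec r^{N+2}$ for $l>j$. If $j\ge m+2$, both terms containing $h$ are $\prec r^{2N}$. So $2\,\zeta\cdot\nabla a_j+B_ja_j\prec r^{N+2}$. Integrate the equation of Lemma~\ref{lem:finite}(1) along radial segments starting in $\{t<0\}$, where $a_j=0$. These segments stay in $\Omega_\tau$, and Gronwall's inequality gives $a_j\prec r^{N+2}$.

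For $j=m+1$ we obtain instead
\[
2\,\zeta\cdot\nabla a_{m+1}+B_{m+1}a_{m+1}+h(\zeta,\zeta)a_m\prec r^{N+2}.
\]
The symbol $a_m$ has no zeros on the punctured cone near the original point $0$, and \eqref{eq:gauge} holds. So Lemma~\ref{lem:finite}(2) gives $a_{m+1}\prec r^{N+2}$ in the same way. Finally $h\prec r^{N+2}$, because $h\mapsto h(\zeta,\zeta)a_m$ is injective on trace-free tensors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By \eqref{eq:flat}, the inequality in \eqref{eq:boot} holds with a factor $1/2$ wherever $\rho(\tau)\ge\tau/2$. This is so if $\tau\ge2s$. It is also so if $\eps\ge s$, because then $s+\eps\log s\le-s$, and hence $\rho(\tau)\ge s$.

In the remaining range $\tau\le2s$, $\eps\le s$, the radius $r(\tau)$ tends to zero uniformly as $s\to0$. Fix $s$ so that $Cr(\tau)\le1/2$ in this range, with $C$ as in Lemma~\ref{lem:improve}.

Then \eqref{eq:boot} holds for $\eps=1$. Whenever it holds on $[\eps,1]$, it holds at $\eps$ with a factor $1/2$. By continuity it holds for all $\eps>0$. As $\eps\to0$ we have $r(\tau)\to0$ for every $\tau<s$. So $w=0$ for $t<s$, and in particular near the original point $0$.
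\end{proof}

\section{The estimate on small spheres}\label{sec:spheres}

It remains to prove Lemma~\ref{lem:bound}. In this section connections, frames and volume refer to $\hat g$. Until the final proof, constants are also independent of $r_0$ and $\ell$.

\subsection{An operator on the sphere bundle}
Replace $L_j$ by $r^{(n+2)/2}L_jr^{(2-n)/2}$, and conjugate $T$ and $\tA$ correspondingly. This cancels the first-order term created by the conformal change. By \eqref{eq:sigma} and \eqref{eq:q},
\[
-L_1=\nabla_i\nabla_i+\cdots,\qquad -L_2=\nabla_i(\delta_{il}+h_{il})\nabla_l+\cdots .
\]
The omitted terms have order at most one and coefficients $O(r_0r)$. For $L_1$ the derivatives of these coefficients obey the same bound. By \eqref{eq:boot}, $\nabla^jh=O(q^4)$ for $j\le3$.

Let $S_y$ be the unit sphere in the tangent space at $y$. On functions on $S_y$, let $D$ be the operator which multiplies spherical harmonics of degree $j$ by $2j+n-2$. We use the inner product $\langle\mu,f\rangle=\int_{S_y}D\mu\cdot f$, with norm $|\cdot|$. These spaces form a bundle with the metric connection $\nabla$. Its curvature is
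\[
R_{il}\mu=[\nabla_i,\nabla_l]\mu=-d\mu\bigl(R(e_i,e_l)\theta\bigr),\qquad \theta\in S_y,
\]
a first-order operator on the sphere of size $O(q^2)$, with $\nabla R_{il}=O(q^3)$.

On harmonic polynomials of degree $j$ put
\[
Z_i=(2j+n-2)\theta_i-|\theta|^2\partial_i,\qquad M_{il}=\theta_i\partial_l-\theta_l\partial_i .
\]
The $Z_i$ form a parallel family of first-order pseudodifferential operators on the spheres. Direct calculation gives $Z_i^*=\partial_i$ and
\begin{equation}\label{eq:algebra}
\begin{gathered}
Z_iZ_i=0,\qquad [Z_i^*,Z_l]=\delta_{il}D-2M_{il},\\
Z_lZ_i^*-Z_iZ_l^*=-(D-2)M_{il}.
\end{gathered}
\end{equation}

For a solution $u$ put $f(y,\theta)=u(\exp_y\theta)$. Then $\nabla_if$ is the derivative of $u$ along a Jacobi field. It is therefore computed from $f(y,\cdot)$ by tangential differentiation and the Dirichlet-to-Neumann map of $L_1$ on $\hat B_y$. In the Euclidean case $\nabla_if=Z_i^*f$. In general
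\begin{equation}\label{eq:connection}
\nabla_if=(Z_i+E_i+F_i)^*f ,
\end{equation}
where $E_i$ is a scalar operator of order one with $\nabla^jE_i=O(q^{2+j})$, and $F_i$ has order zero with $\nabla^jF_i=O(r_0r)$. These bounds refer to the finitely many pseudodifferential seminorms used below.

To verify this, let $Z_i+E_i$ be the operator obtained from the scalar Laplacian of $\hat g$. The ball $\hat B_y$ is a rescaled ball of radius $q$ in a metric of bounded geometry. So in normal coordinates its metric and its Jacobi fields differ from the Euclidean ones by $O(q^2)$, and each $y$-derivative gains a factor $q$. The Dirichlet-to-Neumann map depends smoothly on the coefficients, which gives the bounds for $E_i$. The lower-order terms of $L_1$ do not affect its principal symbol, which gives those for $F_i$.

By \eqref{eq:connection}, $\nabla_i\langle\mu,f\rangle=\langle(\nabla_i+Z_i+E_i+F_i)\mu,f\rangle$ for any section $\mu$. Hence $-L_2\langle\mu,f\rangle=\langle P\mu,f\rangle$ for a second-order operator $P$. Expanding it and using $Z_iZ_i=0$, we find
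\[
P=H+2\cX+Q+Q',
\]
where
\[
H=\nabla_i(\delta_{il}+h_{il})\nabla_l,\qquad \cX=Z_i\nabla_i,\qquad Q=Q_1^i\nabla_i+Q_2 .
\]
Here $Q_1^i$ and $Q_2$ are scalar operators on the spheres, of orders one and two, whose $j$th covariant derivatives are $O(q^{2+j})$ for $j\le2$. The remainder satisfies $|Q'\mu|\le Cr_0r(|\nabla\mu|+|D\mu|)$.

\begin{lemma}\label{lem:apriori}
If $r_0$ is small enough, then for smooth $\mu$ with compact support over $\Omega$,
\[
\mathcal E(\mu):=\int_\Omega\bigl(|D^{1/2}\nabla\mu|^2+r^2|D^{3/2}\mu|^2\bigr)\le C\int_\Omega|P\mu|^2 .
\]
\end{lemma}

\begin{proof}
Put $P_0=H+2\cX+Q$, and write $(\cdot,\cdot)$ for the integrated inner product. Then
\[
\|P_0\mu\|^2\ge\|P_0\mu\|^2-\|P_0^*\mu\|^2=([P_0^*,P_0]\mu,\mu).
\]
The main term is $4[\cX^*,\cX]$. By \eqref{eq:algebra},
\[
[\cX^*,\cX]=-[Z_i^*,Z_l]\nabla_i\nabla_l-Z_lZ_i^*R_{il}=D\bigl(\nabla^*\nabla+\tfrac12M_{il}R_{il}\bigr).
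\]
This is a form of the Guillemin--Kazhdan identity \cite{GK,PSU}. The operator $M_{il}R_{il}$ preserves degrees. If $\mu$ has degree $j$ and spherical gradient $v$, then by \eqref{eq:curv}
\[
\tfrac12\int_{S_y}M_{il}R_{il}\mu\cdot\mu=-\int_{S_y}\sec(\theta,v)|v|^2\ge r^2j(j+n-2)\int_{S_y}\mu^2 .
\]
To include degree zero we use a Hardy inequality. By \eqref{eq:sigma} and $n\ge3$, the metric $\hat g$ satisfies $\operatorname{div}\nabla\sigma\ge r^2+|d\sigma|^2$. Expanding $\|\nabla\mu+\frac12d\sigma\,\mu\|^2\ge0$ gives $\|\nabla\mu\|^2\ge\frac12\|r\mu\|^2$. We conclude that $([\cX^*,\cX]\mu,\mu)\ge c\,\mathcal E(\mu)$ with $c>0$.

Since $H$ is symmetric, the other terms of $[P_0^*,P_0]$ are multiples of $[H,\cX]$, $[H,Q]$, $[\cX^*,Q]$, their adjoints, and $[Q^*,Q]$. Each has the form
\[
\nabla B_1\nabla+B_2\nabla+B_3,\qquad B_1,B_2=O(q^2),\quad B_3=O(q^3),
\]
with $B_j$ of order at most $j$ on the spheres. Indeed, a commutator of scalar operators on a sphere drops one order, a derivative of a coefficient gains a factor $q$, and $[\nabla_i,\nabla_l]$ has order one and size $q^2$. Schematically,
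\begin{align*}
[H,\cX]&=Z\nabla(\nabla h)\nabla+ZR\nabla+Z(\nabla R),\\
[Z^*\nabla,Q_1\nabla]&=[Z^*,Q_1]\nabla\nabla+Z^*(\nabla Q_1)\nabla+Q_1Z^*R,\\
[Z^*\nabla,Q_2]&=[Z^*,Q_2]\nabla+Z^*(\nabla Q_2).
\end{align*}
In $[H,Q]$ every term contains a derivative of $Q_1$, $Q_2$ or $h$, or a factor $Q_1R$ or $Q_1\nabla R$. In $[Q^*,Q]$ every coefficient is $O(q^4)$.

The total contribution of these terms is therefore at most
\[
C\int_\Omega\bigl(q^2|D^{1/2}\nabla\mu|^2+q^2|D^{1/2}\nabla\mu|\,|D^{3/2}\mu|+q^3|D^{3/2}\mu|^2\bigr),
\]
which is at most $Cr_0\,\mathcal E(\mu)$ by \eqref{eq:q}. Also $\|Q'\mu\|^2\le Cr_0^2\,\mathcal E(\mu)$. Both errors are absorbed when $r_0$ is small.
\end{proof}

\subsection{The density of the flux}

\begin{proof}[Proof of Lemma~\ref{lem:bound}]
By Lemma~\ref{lem:exist}, $U(\cdot,y)$ is smooth near $\partial\hat B_y$. By Green's formula and the Poisson formula of $\hat B_y$, there is a smooth matrix-valued section $\mu$ with
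\[
(T-\tA)u(y)=\langle\mu,f\rangle
\]
for every solution $u$ near $\hat B_y$. The traces of such solutions are dense, as one sees by solving Dirichlet problems on slightly larger balls. So $\mu=0$ for $t<0$. Since $L_2Tu=0$, the section $P\mu$ represents the functional $u\mapsto L_2\tA u(y)$.

Before conjugation, \eqref{eq:aj} and \eqref{eq:boot} give
\[
L_2\tA u^\alpha=-L_2\sum_{j>m}a_j\nabla^ju^\alpha=O(r^N).
\]
So the normal form of $L_2\tA$, which has order at most $m+2\le J$, has coefficients $O(r^N)$. Interior estimates on $\hat B_y$ cost $r^{-m-2}$, and the conjugated $L_2$ carries a factor $r^2$. Hence $|P\mu|\le Cr^{N-m}$. The $\hat g$-volume is comparable to $r^{-n}dy$ and $N-m=n+1$, so $\int_\Omega|P\mu|^2\le C$.

Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on $\Omega_{1/2}$. The term $[P,\chi]\mu$ is supported where $t\ge1/2$. There $\rho\ge1/4$ and $U$ is the fixed kernel of Lemma~\ref{lem:start}, so this term is bounded independently of $s$ and $\eps$. Lemma~\ref{lem:apriori}, applied to $\chi\mu$, now gives
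\[
\int_{\Omega_{1/2}}r^{2-n}|D^{3/2}\mu|^2\,dy\le C .
\]
Finally, $|\langle\mu,f\rangle|\le C|D^{1/2}\mu|\sup|f|$, and $r$ is nearly constant on $\hat B_y$. Undoing the conjugation, we may take $\beta=C|D^{1/2}\mu|$.
\end{proof}

\end{document}
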